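\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calP}{{\mathcal P}}

\title[Disc packings and the Erd\H{o}s--Oler conjecture]{Disc packings in an equilateral triangle and a proof of the Erd\H{o}s--Oler conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Erd\H{o}s--Oler conjecture: for every $k\ge2$, the smallest equilateral triangle that holds $k(k+1)/2-1$ equal discs also holds $k(k+1)/2$ of them. We equip an arbitrary packing with a bond graph that depends on a direction. A discrete Gauss--Bonnet formula then splits the slack in Oler's packing inequality exactly into (i) a defect measure, which counts broken rows of discs averaged over all directions, (ii) a bulk term, and (iii) one boundary term for each side. The last two are estimated locally. The defect measure is estimated by a monotonicity argument, which shows that a vacancy hidden in one direction breaks rows in other directions.
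\end{abstract}

\maketitle

\section{Introduction}

Let $L(n)$ be the least side length of an equilateral triangle containing $n$ points at mutual distances at least $1$. Finding $L(n)$ is the same as finding the densest packing of $n$ equal discs in an equilateral triangle. In 1961 Oler \cite{Oler1,Oler2} proved that
\begin{equation}\label{oler}
2n\le L(n)^2+3L(n)+2 .
\end{equation}
Hence $L(k(k+1)/2)=k-1$, and a piece of the triangular lattice is optimal. The \emph{Erd\H{o}s--Oler conjecture}, which goes back to \cite{Oler2}, says that nothing is gained by removing one point:
\begin{equation}\label{EO}
L\Bigl(\frac{k(k+1)}2-1\Bigr)=k-1\qquad(k\ge2).
\end{equation}
In this paper we prove \eqref{EO} for every $k$ (Theorem \ref{T:main}).

The cases $k\le4$ are contained in the work of Melissen \cite{Melissen}. Payan \cite{Payan} proved the case $k=5$ and indicated that his method extends to $k=6$. For larger $k$ there has, to our knowledge, been only numerical evidence \cite{GL,Amore}; see also the problem list \cite{PM}. The conjecture leaves no room: Graham and Lubachevsky \cite{GL} describe packings which beat the lattice once \emph{two} points are removed.

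Our starting point is the proof by De Luca and Friesecke \cite{DF} of the Heitmann--Radin crystallization theorem \cite{HR}. They use Knill's discrete Gauss--Bonnet theorem \cite{Knill} to decompose the energy of an arbitrary configuration exactly into bulk, perimeter, topological and defect terms, and then control the defect term. We carry this idea over to packings, where no two discs need touch and the bond graph has to be constructed:
$$
\text{packing}\longrightarrow\text{tiling}\longrightarrow\text{rows in each direction}\longrightarrow\text{defect measure}.
$$
Take $N$ points at mutual distances $>1$ in a triangle of integer side $m$. The role of the energy is played by the slack in \eqref{oler},
\begin{equation}\label{energy}
\calE=m^2+3m+2-2N,
\end{equation}
and \eqref{EO} amounts to $\calE>2$. We give each pair of neighbours an arc of directions, which shrinks as the pair is stretched. For each direction, the pairs whose arc contains it link up into rows. Averaging the number of loose row ends gives a defect measure $\mu$, and Gauss--Bonnet yields the identity
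\begin{equation}\label{intro:decomp}
3\,\calE=\mu+\calE_{bulk}+\calE_1+\calE_2+\calE_3
\end{equation}
(Theorem \ref{T:geo}), where $\calE_i$ belongs to the $i$-th side.

An interior vacancy in the lattice breaks three rows and has $\mu=6$, which is exactly the critical value. The difficulty is that a vacancy can be spread along a row, so that in some direction no row is broken. Proposition \ref{P:rows} overcomes this. The stretched row loses its bonds quickly as the direction turns, and each lost bond forces an additional row.

Several ingredients have precedents. Writing the slack as a sum over triangles and boundary edges is the method of \cite{FG,GWZ}. Delaunay triangles of saturated packings are a standard tool, see e.g.\ \cite{CW}. Selecting neighbours by angular sectors recalls Yao's graphs \cite{Yao}, and bond graphs are split into rows in \cite{FK}. The proof below is self-contained and needs no computer. Its local estimates reduce by concavity to finitely many values, which we list.

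\section{Discrete differential geometry of packings}\label{S:geo}

\subsection{Configurations}\label{S:conf}
Let $T$ be a closed equilateral triangle of integer side $m\ge3$. We call its sides \emph{walls}. Let $X\subset T$ be a set of \emph{particles} with mutual distances $>1$ whose cardinality $N$ is as large as possible. Then every point of $T$ is within distance $1$ of $X$.

The points of $T$ within distance $1$ of a corner form a set of diameter $1$. This set contains exactly one particle, which we move to the corner. We then perturb the remaining particles so that they lie in the interior of $T$, no point of $T$ has four nearest particles, and no point of $\partial T$ has three. The new configuration still has maximal cardinality, and we fix it from now on.

\subsection{Tiles}
Divide $T$ into the Voronoi cells of $X$. A \emph{Voronoi vertex} is an interior point with three nearest particles, or a point of a wall with two. In the first case its \emph{tile} is the triangle spanned by the three particles. In the second case it is the \emph{trapezoid} spanned by the two particles and their \emph{feet}, that is, their orthogonal projections onto the wall. (A corner is its own foot.)

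The tiles form a side-to-side tiling of $T$. Indeed, let $o\ne o'$ be Voronoi vertices at distances $\rho,\rho'$ from $X$, and consider the affine function
$$
y\mapsto(|y-o|^2-\rho^2)-(|y-o'|^2-\rho'^2),
$$
whose gradient is $2(o'-o)$. At a particle nearest to $o$ it is $\le0$, with equality only if that particle is also nearest to $o'$. If $o$ is on a wall, the function decreases strictly from a particle to its foot, unless $o'$ is on the same wall, in which case it stays constant. So it is $\le0$ on the tile of $o$, and likewise $\ge0$ on that of $o'$, and the two tiles can meet only in a common vertex or side. A side of a tile that is not in $\partial T$ corresponds to a segment of the Voronoi diagram, and is shared with the tile of the other end of that segment. Hence the tiles cover $T$.

An \emph{edge} is a side of a tile joining two particles. Each edge belongs to two tiles and has length in $(1,2]$. From now on, \emph{triangle} means triangular tile. Triangles have circumradius at most $1$, so their angles lie in $(\pi/6,2\pi/3)$. In two adjacent triangles, the angles opposite the common edge add up to at most $\pi$. We write $a$ for the area of a triangle divided by $\sqrt3/4$. Since the largest angle lies in $[\pi/3,2\pi/3)$, we have $a\ge1$.

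Consider a trapezoid, with its wall horizontal and its particles $p,q$ at heights $h_p,h_q$, where $p$ is on the left. Let $w$ be its width, $d=|p-q|$ and $S=h_p+h_q$. Write $p=o+\rho(-\cos\alpha,\sin\alpha)$ and $q=o+\rho(\cos\alpha',\sin\alpha')$ with $\alpha,\alpha'\ge0$. Put $\zeta=(\alpha+\alpha')/2$ and $\theta=(\alpha'-\alpha)/2$. Then $\theta$ is the direction of $q-p$, and
\begin{equation}\label{trap}
d=2\rho\cos\zeta,\qquad |\theta|\le\zeta<\tfrac\pi3,\qquad w=d\cos\theta>\tfrac12,\qquad S=w\tan\zeta .
\end{equation}
We define
$$
c=\tfrac2{\sqrt3}\,wS+w-1 .
$$

\subsection{Discrete Gauss--Bonnet}
Let $t$ be the number of triangles and $P$ the number of trapezoids. Thus $P$ is the combinatorial perimeter, in the sense of \cite{DF}, of the graph of edges. The Voronoi diagram has $N$ faces and $t+P$ vertices of degree three, so Euler's formula gives $t=2N-2-P$. There are $(3t+P)/2$ edges, and we obtain the Gauss--Bonnet formula
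\begin{equation}\label{GB}
\sum_{p\in X}(6-\deg p)=6+2P .
\end{equation}
The tiles fill $T$ and the widths add up to $3m$. Therefore
\begin{equation}\label{slack}
\calE=\sum_{\rm triangles}(a-1)+\sum_{\rm trapezoids}c .
\end{equation}

\subsection{Bond graph}
To a segment of length $d\ge1$ we assign the \emph{parameter} $x$ and the \emph{stretch} $\tau$,
$$
x=\frac{d^2-1}2,\qquad
\tau=\frac6\pi\arcsin\frac d2-1\ \text{ if }d\le\sqrt3,\qquad \tau=1\ \text{ if }d\ge\sqrt3 .
$$
For $d\le\sqrt3$ the stretch is convex in $d$ with slope greater than $1$, and $\tau=\frac12+\frac3\pi\arcsin(x-\frac12)$. It follows that
\begin{equation}\label{tau}
\begin{gathered}
d-1\le\tau\le1.37(d-1)\quad(d\le2),\\
\tau\le\tfrac98x,\qquad \tau\le x+0.01,\qquad \tau\le\bar\tau(x):=\min\{1,\;0.98x+0.02\}.
\end{gathered}
\end{equation}
(For the last bound, note that $\tau\le x$ when $x\ge\frac12$.)

A \emph{cluster} is a convex polygon of one of two kinds:
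\begin{itemize}
\item a quadrilateral made of two triangles, with two consecutive sides shorter than $1.38$;
\item a pentagon made of three triangles, with all sides shorter than $1.38$ and all angles at least $\pi/3$.
\end{itemize}
A pentagon is \emph{wide} if all five diagonals are longer than $1.3$. Fix a family of clusters with disjoint interiors; it will be chosen in Section \ref{S:bulk}.

Every edge and every diagonal of a cluster gets the \emph{standard strength} $\sigma=1-\tau$, with one exception. In a wide pentagon, the diagonal that cuts off a vertex with angle $\beta$ and sides $1+\epsilon',1+\epsilon''$ gets the strength
\begin{equation}\label{wide}
\sigma=\Bigl(2-\frac3\pi\beta-\frac23(\epsilon'+\epsilon'')\Bigr)_+ .
\end{equation}
This applies to all five diagonals, including the two that are edges. Segments of positive strength are \emph{particle bonds}. The \emph{arc} of the bond $pq$ at $p$ is the open interval of directions centred at the direction of $q-p$, with half-width $\pi\sigma/6$.

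The \emph{layer} of a wall consists of the particles of its trapezoids. A particle of the layer, at height $h$ above the wall, is \emph{low} if $h\le\frac12$, \emph{middle} if $\frac12<h\le\frac1{\sqrt2}$, and \emph{high} if $\frac1{\sqrt2}<h\le1$. Put
$$
\eta=\tfrac3\pi\arcsin h\ \text{ for low and middle particles},\qquad\eta=1\ \text{ for high particles}.
$$
Low particles satisfy $\eta\le h$. Each low or middle particle is joined to its foot by a \emph{wall bond}, which has length zero at a corner. Its arc is the open interval centred at the outer normal of the wall, with half-width $\pi(1-\eta)/3$. A particle in two layers is treated separately for each.

Two bonds can meet only at a common particle, or as crossing diagonals of a cluster.

\begin{lemma}[Disjoint arcs]\label{L:arcs}
{\rm(a)} A particle bond of length $d$ has $\sigma\le2-d$.

{\rm(b)} The arcs at a particle are pairwise disjoint. The arc of a wall bond does not contain the direction to any other particle.

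{\rm(c)} Crossing bonds have disjoint arcs, at whichever ends these are taken.
\end{lemma}

\begin{proof}
(a) For standard strengths this is \eqref{tau}. For \eqref{wide}, put $b=3\beta/\pi-1\in[0,1]$. We need $d\le1+b+\frac23(\epsilon'+\epsilon'')$. Since $d$ is convex in $(\epsilon',\epsilon'')$, we may assume $\epsilon',\epsilon''\in\{0,0.38\}$. If both vanish, then $b$ is the stretch of the diagonal and \eqref{tau} applies. Otherwise we use $2-2\cos\beta\le1.02+2b$, which gives in the two remaining cases
$$
d^2\le1.552+2.76\,b<(1.253+b)^2,\qquad d^2\le1.95+3.81\,b<(1.5+b)^2 .
$$

(b) Seen from a particle with a wall bond, every other particle makes an angle of at least $\frac\pi2-\frac\pi3\eta$ with the outer normal. Particle bonds have half-width at most $\pi/6$, and two outer normals differ by $2\pi/3$. This proves all assertions on wall bonds.

Suppose the arc at $p$ of a standard bond $pq$ contains $\psi$, and write $e_\psi$ for the unit vector of direction $\psi$. The half-width equals $\arccos(d/2)-\pi/6$, so $q$ is at distance less than $1$ from both points $p+e_{\psi\pm\pi/6}$. Its squared distance from $p+\sqrt3e_\psi$ is at most $d^2+3-3d\le1$. Thus $q$ lies in the Reuleaux triangle with these three vertices. That set has diameter $1$, so $q$ is unique.

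Now consider a vertex of a wide pentagon. It suffices to treat its two sides and two diagonals, since the arcs of the sides then separate those of the diagonals from all others. We must show that the angle between two of these bonds is at least the sum of their half-widths.

The diagonal in \eqref{wide} meets the side of length $1+\epsilon'$ at the angle $\frac{\pi-\beta}2-\chi$, where
$$
\tan\chi=\frac{\epsilon'-\epsilon''}{2+\epsilon'+\epsilon''}\cot\frac\beta2\le\frac{\sqrt3}2\epsilon' .
$$
The two half-widths add up to at most $\frac\pi6(1-\epsilon')+\frac\pi3-\frac\beta2-\frac\pi9\epsilon'=\frac{\pi-\beta}2-\frac{5\pi}{18}\epsilon'$. This suffices because $\frac{5\pi}{18}>\frac{\sqrt3}2$.

For any other pair, let $d,d'$ be the lengths, $\alpha$ the angle and $r$ the distance between the far ends. Put $s=d+d'-2$ and $\Delta=|d-d'|$. Then $r^2-\Delta^2=4dd'\sin^2\frac\alpha2\le(2+s)^2\alpha^2/4$. By (a) it is enough that $\alpha\ge\frac\pi6(2-s)$, which follows from
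$$
r^2\ge\Delta^2+\tfrac{\pi^2}9\bigl(1-\tfrac{s^2}4\bigr)^2 .
$$
For a side and the diagonal not next to it, $r>1.3$, $s\ge\Delta$ and $\Delta\le1$. For two diagonals, $r>1$, $s\ge0.6+\Delta$ and $\Delta\le0.7$. With $s$ replaced by its lower bound, the right side is convex in $\Delta$. Its endpoint values are below $1.10$ and $1.62$ in the first case, and below $0.91$ and $0.86$ in the second.

(c) Label the crossing diagonals $v_0v_2$ and $v_1v_3$ so that $v_0v_1$ and $v_1v_2$ are bonds, and let $y$ be the crossing point. The two angles between the diagonals are the exterior angles at $y$ of $v_0v_1y$ and $v_1v_2y$. Each is a sum of two angles between a diagonal and a side. By (b), each is at least the sum of the half-widths of the two diagonals.
\end{proof}

\subsection{Rows and the defect measure}
Choose the $i$-th wall as horizontal \emph{base}, with $T$ above it, and call the other two walls \emph{lateral}. Let $|\psi|<\pi/6$. A bond is \emph{outgoing} at $p$ if its arc at $p$ contains $\psi$, and \emph{incoming} if that arc contains $\psi+\pi$. In both cases we call it \emph{active}.

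By Lemma \ref{L:arcs}, the active bonds split $X$ into paths, the \emph{$\psi$-rows}; a row may consist of a single particle. The rows are pairwise disjoint polygonal lines running from left to right. Wall bonds to the base are never active. Those to the left and right wall are active exactly when
\begin{equation}\label{active}
\eta<\tfrac12-\tfrac3\pi\psi\qquad\text{and}\qquad\eta<\tfrac12+\tfrac3\pi\psi ,
\end{equation}
respectively. Let $l^-(\psi)$ be the number of particles without incoming bond, and $l^+(\psi)$ the number without outgoing bond.

A wall is \emph{regular} if its layer has exactly $m+1$ particles and all of them are low. Define
$$
e(\psi)=l^-(\psi)+l^+(\psi)+\sharp\{\text{inactive wall bonds to regular lateral walls}\},
$$
$$
\mu_i=\frac3\pi\int_{-\pi/6}^{\pi/6}e(\psi)\,d\psi,\qquad \mu=\mu_1+\mu_2+\mu_3 .
$$
We call $\mu$ the \emph{defect measure}.

Suppose both lateral walls are regular, with $n^-$ inactive wall bonds on the left and $n^+$ on the right. Counting the rows from either end gives $l^--n^-=l^+-n^+$. In this case, therefore,
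\begin{equation}\label{parity}
e=2(l^-+n^+)=2(l^++n^-).
\end{equation}

\section{Geometric energy decomposition}\label{S:energy}

For a triangle whose edges have stretches $\tau_1,\tau_2,\tau_3$, put
$$
F=a-1-\tfrac13(\tau_1+\tau_2+\tau_3).
$$
Let
$$
g=\sum_{\rm particle\ bonds}\sigma-\sum_{\rm edges}(1-\tau)
$$
be the strength gained in the clusters. Let $\nu_i=2$ if the $i$-th wall is regular, and $\nu_i=1$ otherwise. In a trapezoid, $\tau$ denotes the stretch of $pq$.

\begin{theorem}[Geometric energy decomposition]\label{T:geo}
For any family of clusters, the identity \eqref{intro:decomp} holds with
$$
\calE_{bulk}=3\sum_{\rm triangles}F+2g,\qquad
\calE_i=\sum_{{\rm trapezoids\ of\ wall}\ i}\bigl(3c-\tau-\nu_i(\eta_p+\eta_q)\bigr).
$$
\end{theorem}

\begin{proof}
As the base varies, the directions $\psi$ and $\psi+\pi$ run once through the circle, apart from six values. So the terms $l^\pm$ contribute to $\mu$ the total measure, in units of $\pi/3$, of the directions not covered by arcs:
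$$
6N-2\sum_{\rm particle\ bonds}\sigma-2\sum_{\rm layers}(1-\eta).
$$
The last sum has $P+3$ terms. By \eqref{GB} the constants cancel, and we are left with
$$
2\sum_{\rm edges}\tau-2g+2\sum_{\rm layers}\eta .
$$
By \eqref{active}, each wall bond to a regular wall contributes a further $2\eta$. Every edge lies in two tiles, and $\eta=0$ at the corners. Hence
$$
\mu=\sum_{\rm triangles}(\tau_1+\tau_2+\tau_3)-2g+\sum_{i=1}^3\ \sum_{{\rm trapezoids\ of\ wall}\ i}\bigl(\tau+\nu_i(\eta_p+\eta_q)\bigr).
$$
Subtract this from three times \eqref{slack}.
\end{proof}

\section{A missing particle forces defects}\label{S:rows}

We first need to measure how unevenly particles are spaced along a wall. For a trapezoid put $b=(1-w)_+$ if neither of its particles is high, and $b=0$ otherwise. Let $B_i$ be the sum of $b$ over the $i$-th wall.

A \emph{lining} of a wall is a set of exactly $m+1$ particles, consisting of all its wall-bonded particles below some height. There is at most one lining, and it contains both corners. Let its feet be at distances $0=s_0<\dots<s_m=m$ from one end of the wall. We call the numbers $s_j-j$ the \emph{offsets} seen from that end. If there is no lining, the only offset is $0$.

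Since $w>\frac12$, two consecutive feet of the lining at distance less than $1$ belong to one trapezoid. So the sequence $s_j-j$, which starts and ends at $0$, has total decrease at most $B_i$. Its oscillation is therefore at most $B_i$. The offsets seen from the other end are the numbers $j-s_j$. Consequently
\begin{equation}\label{offset}
\gamma+\tilde\gamma\ge-B_i\quad\text{for offsets $\gamma,\tilde\gamma$ of wall $i$ seen from opposite ends}.
\end{equation}
In particular every offset is at least $-B_i$.

\begin{proposition}[Turning the direction]\label{P:rows}
Suppose $N<(m+1)(m+2)/2$. Take wall $i$ as base, and suppose that the number $\kappa$ of regular lateral walls is at least $1$. Then there are offsets $\gamma,\gamma'$ of the two lateral walls, seen from the apex, such that
$$
\mu_i\ge\kappa\Bigl(1+\frac{\gamma+\gamma'}2\Bigr).
$$
\end{proposition}

\begin{proof}
If $e$ never vanishes, then $e\ge\kappa$ everywhere, by \eqref{parity} when $\kappa=2$. We then take $\gamma=\gamma'=0$. So assume $e(\psi_0)=0$.

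\smallskip
{\bf Step 1: A short row.} There are exactly $m+1$ rows for the direction $\psi_0$, and each runs from the left wall to the right wall. By \eqref{active}, their first particles and their last particles form linings. Being disjoint, the rows meet both walls in the same order. Number them $R_0,\dots,R_m$ from the apex. Since $N<1+2+\dots+(m+1)$, some row $R_j$ has at most $j$ particles. Let $r(\psi)$ be the number of bonds of $R_j$, including its two wall bonds, that are inactive for the direction $\psi$.

\smallskip
{\bf Step 2: Each lost bond forces a loose end.} Let $\psi>\psi_0$. We claim that $l^-(\psi)\ge r(\psi)$.

Suppose a $\psi$-active particle bond, not belonging to $R_j$, crosses a bond of $R_j$, or has the same left end, or has the same right end. By Lemma \ref{L:arcs} their arcs, taken from left to right, are disjoint intervals in $(-\pi/2,\pi/2)$. These contain $\psi$ and $\psi_0$ respectively, so the $\psi$-active bond has the larger slope. Hence a $\psi$-row can reach $R_j$ only from below and can leave it only upwards. Once above $R_j$, it stays above.

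Let $U$ be the set of particles of $R_j,\dots,R_m$. We have shown that each $\psi$-row meets $U$ in an initial segment. The following distinct particles are last particles of such segments:
\begin{itemize}
\item the last particles of $R_j,\dots,R_m$, whose right wall bonds stay active by \eqref{active};
\item the left ends of the particle bonds of $R_j$ that are inactive for $\psi$.
\end{itemize}
If there are $r'$ of the second kind, then at least $m-j+1+r'$ of the $\psi$-rows start in $U$. By \eqref{active}, no new left wall bond has become active. So at most $m-j+1$ of these rows start with a wall bond, and at most $m-j$ do if the left wall bond of $R_j$ is inactive. This proves the claim.

By reflection, $l^+(\psi)\ge r(\psi)$ for $\psi<\psi_0$. Using \eqref{parity} when $\kappa=2$, we get $e(\psi)\ge\kappa\,r(\psi)$ for all $\psi$.

\smallskip
{\bf Step 3: The short row is stretched.} Let $h,h'$ be the heights of the first and last particle of $R_j$ above their walls, and $\eta,\eta'$ the corresponding values. By Lemma \ref{L:arcs}(a) and \eqref{active},
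$$
\frac3\pi\int_{-\pi/6}^{\pi/6}r\,d\psi\ \ge\ \sum(1-\sigma)+\eta+\eta'\ \ge\ \sum(d-1)+\frac{\sqrt3}2(h+h').
$$
The sums run over the particle bonds of $R_j$, of which there are at most $j-1$. The two feet of $R_j$ are at distances $j+\gamma$ and $j+\gamma'$ from the apex, where $\gamma,\gamma'$ are offsets. Projecting $R_j$ onto the base gives
$$
j+\frac{\gamma+\gamma'}2\le\sum d+\frac{\sqrt3}2(h+h').
$$
So the mean of $r$ is at least $1+(\gamma+\gamma')/2$.
\end{proof}

When the base is irregular, we shall count loose ends along the base directly. Write $[s]=\min\{s_+,\frac12\}$. For a trapezoid put
$$
\vartheta=\tfrac3\pi|\theta|,\qquad \Pi=\bigl[\tfrac\tau2+\vartheta\bigr]+\bigl[\tfrac\tau2-\vartheta\bigr],
$$
and let $\Pi_i$ be the sum of $\Pi$ over the $i$-th wall.

\begin{lemma}[Loose ends at the base]\label{L:base}
If both walls other than wall $i$ are regular, then $\mu_i\ge2\Pi_i$.
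\end{lemma}

\begin{proof}
Take a trapezoid of the base, and let $\psi<\theta-\frac\pi6(1-\tau)$. We claim that $p$ has no outgoing bond. Such a bond would differ from $pq$. It cannot enter the trapezoid, so its direction is at least $\theta$, and its arc contains $\theta$. By Lemma \ref{L:arcs}(b), it must be a particle bond $pr$, and $|p-q|\ge\sqrt3$. Moreover $\angle qpr<\pi/6$.

The tile on the other side of $pq$ has an angle greater than $\pi/6$ at $p$, unless it is a trapezoid and $p$ is a corner. In that case no other particle bond leaves $p$. So $pr$ passes through this tile and is a cluster diagonal that is not an edge. The cluster has the long side $pq$, so it is a quadrilateral, and $|p-r|<\sqrt3$. Its angle $\angle pqr$ is a sum of two triangle angles and so exceeds $\pi/3$. It is acute because $|p-r|<|p-q|$. The law of sines now gives $\sin\angle qpr>\frac12$, a contradiction.

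By reflection, $q$ has no incoming bond when $\psi>\theta+\frac\pi6(1-\tau)$. Summing over the trapezoids gives
$$
\frac3\pi\int_{-\pi/6}^0l^+\,d\psi+\frac3\pi\int_0^{\pi/6}l^-\,d\psi\ge\Pi_i ,
$$
and \eqref{parity} completes the proof.
\end{proof}

\section{The bulk term}\label{S:bulk}

A triangle with $F<0$ is called an \emph{ear}, and $\delta=-F$ is its \emph{deficit}. We show that a deficit can be paid by the neighbouring triangle, with the help of cluster diagonals.

In terms of the parameters of the three edges, Heron's formula reads
\begin{equation}\label{heron}
a(x_1,x_2,x_3)^2=1+\tfrac43\Bigl(\sum_ix_i(1-x_i)+2\sum_{i<j}x_ix_j\Bigr).
\end{equation}
The function $a$ is concave on $[0,\frac32]^3$, being a multiple of the square root of the determinant of a $2\times2$ Gram matrix that is affine in the $x_i$. So an affine lower bound for $a$ on a polytope need only be checked at the vertices. We use this repeatedly. From concavity and \eqref{heron},
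\begin{gather}
a(x,u,z)\le1+\tfrac23(x+u+z),\qquad a(x,u,z)\ge a(x,u+z,0),\label{merge}\\
a(x,u,z)\ge a(1,u,z)\quad\text{if }1\le x\le2(u+z).\label{trunc}
\end{gather}

Let a triangle have parameters $x,u,z$. The angle opposite $x$ is non-obtuse exactly when $x\le\frac12+u+z$. Since the circumradius is at most $1$, the vertices satisfy $\sum_{i<j}\lambda_i\lambda_j|p_i-p_j|^2\le1$ for all real $\lambda_i$ with sum $1$. The weights $(-1,1,1)$ and $(-\frac13,\frac23,\frac23)$ give
\begin{equation}\label{radius}
x\le1+u+z,\qquad x\le\tfrac98+\tfrac12(u+z).
\end{equation}

Put
$$
D(x)=\tfrac35\bigl(\min\{x,1\}-\tfrac49\bigr),\qquad G(u,z)=\tfrac u4+\tfrac z2-\tfrac1{24}.
$$
Decimals in tables are rounded down. We shall need the following values of $a$:
\begin{equation}\label{box}
\begin{array}{c|c|c|c|c|c|c}
(\frac49,\frac49,0)&(1,\frac49,0)&(1,1,0)&(\frac49,\frac49,\frac49)&(1,\frac49,\frac49)&(1,1,\frac49)&(1,1,1)\\[2pt]\hline
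1.4782&1.5856&1.9148&1.8888&2.1343&2.5231&3
\end{array}
\end{equation}

\begin{lemma}[Surplus of a triangle]\label{L:host}
Let a triangle have parameters $x,u,z$.

{\rm(a)} If $x,u,z\ge\frac49$, then $F\ge D(x)+D(u)+D(z)$.

{\rm(b)} If $\frac49\le x\le\frac12+u+z$ and $z\le\min\{u,\frac49\}$, then $F\ge\min\{D(x),G(u,z)\}$.
\end{lemma}

\begin{proof}
(a) By \eqref{trunc} we may replace parameters above $1$ by $1$. On $[\frac49,1]$ the function $\frac13\bar\tau+D$ is affine. It is less than $0.152$ at $\frac49$ and equals $\frac23$ at $1$. The claim follows from the last four entries of \eqref{box}.

(b) By \eqref{trunc} we may assume $x\le1$. By \eqref{tau}, $F$ is at least
$$
f(x,u,z):=a(x,u,z)-1-\tfrac13\bigl(\bar\tau(x)+\bar\tau(u)\bigr)-\tfrac38z .
$$
With $M=\min\{D(x),G(u,z)\}$ we have these values:
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|r|c||c|r|c}
(x,u,z)&f\ \ &M&(x,u,z)&f\ \ &M\\\hline
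(\frac12,0,0)&-0.022&-1/24&(\frac49,1,0)&0.100&0\\
(1,\frac12,0)&0.129&1/12&(\frac{19}{24},1,0)&0.226&5/24\\
(1,\frac14,\frac14)&0.216&7/48&(1,1,0)&0.248&5/24\\
(1,\frac12,\frac12)&0.545&1/3&(\frac49,\frac{97}{72},0)&0.032&0\\
(\frac49,0,0)&-0.006&-1/24&(\frac34,\frac32,0)&0.217&11/60\\
(\frac49,\frac16,0)&0.095&0&(1,\frac32,0)&1/3&1/3
\end{array}
$$
If $u\le x-\frac12$, then $(x,u,z)$ lies in the tetrahedron spanned by the first four points on the left. There $f\ge G$ by concavity.

Now let $u\ge x-\frac12$, and put $s=x+u\ge\frac49+z$. By \eqref{heron} and \eqref{merge},
$$
a(x,u,z)-a(x,u,0)\ge\frac{2z(1+2s-z)}{3+2s+z}\ge\frac78z .
$$
Thus $f(x,u,z)\ge f(x,u,0)+z/2$.

If $u\le\frac98+\frac x2$, it is therefore enough to prove $f\ge M$ for $z=0$. Cut the polygon
$$
\tfrac49\le x\le1,\qquad(x-\tfrac12)_+\le u\le\min\{\tfrac32,\tfrac98+\tfrac x2\}
$$
along the lines $u=1$ and $D(x)=G(u,0)$. On each piece $f-M$ is concave, and all vertices appear in the table.

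If $u>\frac98+\frac x2$, then $z/2\ge u-\frac98-\frac x2$ by \eqref{radius}. It remains to check $f(x,u,0)+u-\frac98-\frac x2\ge D(x)$ at $(\frac49,\frac{97}{72})$, $(\frac34,\frac32)$ and $(\frac49,\frac32)$. The first two points are in the table. At the third, the left side exceeds $-0.034+0.152>0$.
\end{proof}

The longest edge of an ear is called its \emph{root}.

\begin{lemma}[Shape of an ear]\label{L:ear}
Let $x$ be the parameter of the root of an ear, and $y$ the sum of the other two parameters. Then $x\ge\frac49$, $x\le1.34$ and $y\le0.43$. The two angles at the root are less than $\pi/3$. If the ear is not obtuse, then $x\le\frac7{12}$. Moreover
\begin{gather}
\delta\le D(x),\qquad\delta+y\le\tfrac x2-\tfrac16,\label{ear1}\\
\delta\le0.016+\tfrac23\bigl(x-\tfrac12-\tfrac32y\bigr)_+,\label{ear2}\\
a-1.27\,y\ge1.31-0.36\min\{x,1\}.\label{ear3}
\end{gather}
\end{lemma}

\begin{proof}
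If the second largest parameter were at least $\frac49$, Lemma \ref{L:host} would give $F\ge0$; in part (b), take $u$ to be the largest parameter. So $y<\frac89$.

Suppose $x\le\frac49$. As $y\le2x$, \eqref{heron} and \eqref{merge} give $a^2\ge a(x,0,0)^2+\frac43y$, and hence $a\ge a(x,0,0)+\frac38y$. With $\tau$ the stretch of the root,
$$
F\ge\tfrac2{\sqrt3}\sin\tfrac{\pi(1+\tau)}3-1-\tfrac\tau3 .
$$
The right side is concave in $\tau$, vanishes at $x=0$, and exceeds $0.001$ at $x=\frac49$. This contradicts $F<0$, so $x>\frac49$.

By \eqref{merge} and \eqref{tau},
$$
F\ge f_0(x,y):=a(x,y,0)-1-\tfrac13\bar\tau(x)-\tfrac38y ,
$$
and $f_0$ is concave on each side of the line $x=1$. Let $\calP$ be the pentagon with the following vertices:
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c|c}
(x,y)&(\frac49,0)&(1,0)&(\frac54,\frac14)&(1.34,0.43)&(1,\frac13)\\\hline
a(x,y,0)&1.1529&1&1.2909&1.5019&1.4782\\
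f_0&0.001&-1/3&-0.137&0.007&0.019
\end{array}
$$
The part of $[\frac49,\frac32]\times[0,\frac89]$ that satisfies \eqref{radius} and lies outside $\calP$ is cut by $x=1$ into two convex polygons. Their vertices are the three points of the table with $f_0>0$, together with $(\frac49,\frac89)$, $(1,\frac89)$, $(\frac32,\frac34)$ and $(\frac32,\frac89)$. At these four points $f_0>0.1$. Hence $(x,y)\in\calP$.

This gives the bounds on $x$ and $y$. It also gives the assertion on non-obtuse ears, since $x\le\frac12+y$ implies $x\le\frac7{12}$ on $\calP$. An angle at the root is acute, and its squared sine is at most $(1+2y)/(1+2x)\le\frac59$. The inequalities \eqref{ear1} and \eqref{ear3} follow from the five vertices. For \eqref{ear2}, also cut $\calP$ along $x=\frac12+\frac32y$. The only new vertex is $(\frac12,0)$, where $f_0>-0.016$.
\end{proof}

For a trapezoid, let $\delta$ be the deficit of the ear whose root is $pq$, and $\delta=0$ if there is none. Let $\delta_i$ be the sum of $\delta$ over the $i$-th wall.

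\begin{proposition}[Bulk estimate]\label{P:bulk}
The clusters can be chosen so that
$$
\calE_{bulk}\ge-3(\delta_1+\delta_2+\delta_3).
$$
\end{proposition}

\begin{proof}
Ears whose root borders a trapezoid account for the right side. Attach every other ear to the triangle across its root, called its \emph{host}. If that triangle is itself an ear, the two have the same root, because $0.43<\frac49$. In that case one of them is not obtuse, and we regard it only as the host of the other.

This produces disjoint groups, each made of a host and its ears. All remaining triangles have $F\ge0$. We show that each group satisfies $\sum F+\frac23g\ge0$, where $g$ now denotes the gain within the group.

If all parameters of the host are at least $\frac49$, we form no cluster and use Lemma \ref{L:host}(a) with \eqref{ear1}. Otherwise its smallest parameter $z$ is less than $\frac49$, and it has one or two ears. Note that edges of parameter less than $\frac49$ are shorter than $1.38$.

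\smallskip
a) \emph{One ear.} The angles at the root are less than $\pi/3$ in the ear and less than $2\pi/3$ in the host. So the group is a convex quadrilateral, and we make it a cluster. Let $qq'$ be the root, $p$ the tip of the ear and $r$ the tip of the host. Choose the names so that $qr$ has parameter $u$ and $q'r$ has parameter $z\le u$. Let $x^*$ and $\sigma^*$ be the parameter and strength of $pr$. Expanding $|q-2p+2q'-r|^2\ge0$ gives
$$
x+x^*\le\tfrac54+2y+z+\tfrac u2 .
$$
By \eqref{tau}, $\frac23\sigma^*\ge\frac12(1-x^*)$. Together with \eqref{ear1}, this yields
$$
\delta-\tfrac23\sigma^*\le\min\{D(x),G(u,z)\}.
$$
If the host is not obtuse at $r$, Lemma \ref{L:host}(b) finishes the case. If it is obtuse at $r$, then by our choice it is not an ear, so its $F$ is nonnegative. The ear is then not obtuse, so $x\le\frac7{12}$, $u+z<\frac1{12}$ and $G(u,z)<0$.

\smallskip
b) \emph{Two ears.} The two roots meet at the smallest angle of the host, so the group is a convex pentagon. Each of its angles is the largest angle of an ear or a sum of at least two triangle angles, and hence is at least $\pi/3$. We make it a cluster.

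Let $x,u$ be the parameters of the roots. A root with parameter above $1$ belongs to an obtuse ear, so it faces an acute angle of the host. Thus \eqref{trunc} lets us replace $x,u$ by $\min\{x,1\},\min\{u,1\}$ in lower bounds for the area of the host. We may therefore work on the box $[\frac49,1]^2\times[0,\frac49]$, whose vertices are listed in \eqref{box}.

Suppose the pentagon is not wide. By \eqref{ear1} and \eqref{box},
$$
\sum F\ge f(x,u,z)-D(x)-D(u)\ge-0.42 .
$$
Some diagonal has length at most $1.3$. It is not a root, and its strength is at least $0.645$. So $\frac23g\ge0.43$, as required.

Suppose the pentagon is wide. Let its sides have lengths $1+\epsilon$. Its angles add up to $3\pi$, so the five strengths \eqref{wide} add up to at least $1-\frac43\sum\epsilon$. Hence
$$
\sum F+\tfrac23g\ \ge\ \sum a-\tfrac{11}3-\sum_{\rm sides}\bigl(\tfrac13\tau+\tfrac89\epsilon\bigr).
$$
The two short sides of an ear contribute at most $(\frac38+\frac89)y\le1.27y$ to the last sum. For the side belonging to the host, use $\tau\le z+0.01$ and $\epsilon\le\frac56z+\frac1{60}$. By \eqref{ear3}, it remains to show
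$$
a(x,u,z)\ge1.065+0.36(x+u)+1.075z .
$$
At the first six points of \eqref{box} the right side is at most $1.385$, $1.585$, $1.785$, $1.863$, $2.063$ and $2.263$. So the inequality holds on the box.
\end{proof}

\section{The boundary terms}\label{S:walls}

We begin with some bounds for a single trapezoid. Put $J=2\Pi-\tau$. From the definition of $\Pi$,
\begin{equation}\label{J}
0\le\min\{1-\tau,2\vartheta\}\le J\le1,\qquad J\ge\tau-2\vartheta .
\end{equation}

Suppose $pq$ is the root of an ear. Its tip lies outside the circle about $o$ through $p$ and $q$, so the angle $\beta$ at the tip is at most $\frac\pi2+\zeta$. If $d',d''$ are its short sides, then
$$
x-y-\tfrac12=-d'd''\cos\beta\le(1+y)\sin\zeta .
$$
We use \eqref{ear2} if $\sin\zeta\le\frac12$, and $\delta\le\frac13$ otherwise. In both cases $3\delta\le0.048+2\sin\zeta$. By \eqref{trap}, this is at most $0.048+2S/w$.

Now suppose that both particles are low, or that neither is. Then $|h_p-h_q|\le\frac12$ and $|\theta|\le\pi/6$. Since $d-w=|h_p-h_q|\tan(|\theta|/2)$, we get
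\begin{equation}\label{flat}
w\ge\tfrac{\sqrt3}2,\qquad\vartheta\le S/d,\qquad(1-w)_+\le d-w\le0.27S .
\end{equation}
A root has $d^2\ge\frac{17}9$, so in this situation
\begin{equation}\label{flatear}
\delta>0\quad\Longrightarrow\quad d>1.374,\quad w>1.28,\quad3\delta\le0.048+1.57S .
\end{equation}
If instead $w<1$, then $d^2<\frac54$, $\tau<0.14$ and $1-w\le1-\cos\theta\le0.268\,\vartheta$. By \eqref{J},
\begin{equation}\label{narrow}
w<1\quad\Longrightarrow\quad J\ge1.72\,\vartheta\ge6.4(1-w).
\end{equation}

\begin{proposition}[Regular walls]\label{P:reg}
If wall $i$ is regular, then $\calE_i>3\delta_i+B_i$.
\end{proposition}

\begin{proof}
By \eqref{tau}, \eqref{flat} and $\eta_p+\eta_q\le S$, each trapezoid satisfies
$$
3c-\tau-2(\eta_p+\eta_q)-b-\tfrac32(w-1)\ \ge\ (2\sqrt3\,w-2.7)S+0.13(d-1).
$$
The right side is positive. If $\delta>0$, it exceeds $1.7S+0.048\ge3\delta$, by \eqref{flatear}. Now sum over the wall. It has $m$ trapezoids, so $\sum(w-1)=0$.
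\end{proof}

For irregular walls we distribute one unit of cost among the trapezoids. For a particle that is not low, put $\bar h=\min\{h,\frac{\sqrt3}2\}$ and $v=\sqrt{1-\bar h^2}\in[\frac12,\frac{\sqrt3}2)$. Define
$$
\omega=\begin{cases}
(w-1)_++\frac32(1-w)_+&\text{if $p$ and $q$ are low},\\
\min\{w,2-v\}-\frac12&\text{if exactly one is not low, with value $v$},\\
2-v_p-v_q&\text{if neither is low}.
\end{cases}
$$
In the second case $w\ge v$, because $w>\frac12$ and $w^2+h^2>1$. So $\omega\ge v-\frac12$ there, and $\omega\ge0$ always.

\begin{lemma}[Total weight]\label{L:omega}
On an irregular wall, $\sum\omega\ge1$.
\end{lemma}

\begin{proof}
The corners are low. A maximal run of $r\ge2$ consecutive particles that are not low contributes at least
$$
(v_1-\tfrac12)+\sum_{j<r}(2-v_j-v_{j+1})+(v_r-\tfrac12)\ge1 .
$$
So we may assume that each such particle has two low neighbours. If one of its trapezoids has $w>2-v$, the two contribute at least $(\frac32-v)+(v-\frac12)=1$. So we may also assume that $\omega=w-\frac12$ for all these trapezoids.

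Let $n$ be the number of low particles. Let $B$ be the sum of $1-w$ over the trapezoids with two low particles and $w<1$. Let $A$ be the sum of $\omega$ over all other trapezoids. Then
$$
A-B=m+1-n,\qquad\sum\omega=A+\tfrac32B .
$$
This proves the claim unless $n=m+1$.

In that case $A=B$, and the layer contains a particle $q$ that is not low. Let $w,w'$ be the widths of its left and right trapezoid, and $p$ its left neighbour. Measured from the foot of $q$, the left Voronoi vertex lies at
$$
\frac{h_q^2-h_p^2-w^2}{2w}\ge\frac1{2w}-w .
$$
Likewise the right one lies at most at $w'-\frac1{2w'}$. Hence $w+w'\ge\frac1{2w}+\frac1{2w'}\ge\frac2{w+w'}$. So $A\ge\sqrt2-1$ and $\sum\omega\ge\frac52(\sqrt2-1)>1$.
\end{proof}

\begin{lemma}[Cost of a trapezoid]\label{L:trap}
Every trapezoid satisfies $c\ge\omega$ and
\begin{equation}\label{cost}
3c+J-\eta_p-\eta_q\ \ge\ 4\omega+3\delta+\tfrac12b .
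\end{equation}
\end{lemma}

\begin{proof}
a) \emph{Both particles are low.} Suppose $w<1$. Then $\delta=0$, and $S\ge3.7(1-w)$ by \eqref{flat}. So $c\ge S-(1-w)\ge\omega$. By \eqref{narrow}, the left side of \eqref{cost} is at least $2S+3.4(1-w)\ge10(1-w)$. The right side is $6.5(1-w)$.

Suppose $w\ge1$. Then clearly $c\ge\omega$. By \eqref{J} and \eqref{flat},
$$
3c+J-\eta_p-\eta_q-4\omega\ \ge\ \bigl(2\sqrt3\,w-1-\tfrac2d\bigr)S+\tau-(d-1)\ \ge\ 0 .
$$
If $\delta>0$, the coefficient of $S$ exceeds $1.9$. Also $\tau-(d-1)>0.06$ for parameters in $[\frac49,1.34]$: this function increases and then decreases, and the bound holds at both ends. Now use \eqref{flatear}.

\smallskip
b) \emph{Neither particle is low.} Each of the two satisfies
$$
4(1-v)+\eta\le2\sqrt3\,\bar h .
$$
Indeed $\eta\le1$, and $4(1-v)$ is convex in $\bar h$, so it is enough to check $\bar h=\frac12$ and $\bar h=\frac{\sqrt3}2$. A middle particle has $\eta\le\frac34$, and checking $\bar h=\frac12,\frac1{\sqrt2}$ shows that the inequality then holds with $0.44$ to spare.

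Let $C=2\sqrt3(\bar h_p+\bar h_q)+3\in[6.4,9]$. Let $C_0=0.44$ if a middle particle is present, and $C_0=0$ otherwise. Then \eqref{cost} follows from
$$
C(w-1)+J+C_0\ge3\delta+\tfrac12(1-w)_+ .
$$
For $w\ge1$ this holds by \eqref{flatear} and $3\delta\le1$. For $w<1$ we need $J+C_0\ge9.5(1-w)$. If a middle particle is present, this follows from \eqref{narrow} and $1-w\le0.134$. If both are high, then $|\theta|<0.3$, so $1-w\le\theta^2/2\le0.16\,\vartheta$, and \eqref{narrow} gives $J\ge10(1-w)$.

Finally $J\le1\le\eta_p+\eta_q$, so \eqref{cost} implies $c\ge\omega$.

\smallskip
c) \emph{Exactly one particle is low}, say $p$. Write $h=h_q$ and $v=v_q$. Since $wS\ge vh\ge\frac{\sqrt3}4$, we have $c\ge w-\frac12\ge\omega$.

We first eliminate $h_p$. Put $s=\min\{1,\frac6\pi(h-h_p)\}$. Then $2\vartheta+\tau\ge s/d+d-1\ge s$, so \eqref{J} gives $J\ge s-\tau$. If $s<1$, then $w>0.85$ and $2\sqrt3\,w>1+\frac6\pi$. In either case
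$$
2\sqrt3\,wh_p-\eta_p+J\ge1-\tau-\bigl(1-\tfrac6\pi h\bigr)_+ .
$$
The last term is less than $0.046$, and it vanishes if $q$ is high. If $q$ is middle, concavity of $\arccos$ gives $\eta_q\le\frac12+\frac6\pi(\frac{\sqrt3}2-v)$.

The parameter of $pq$ is at most $\xi=(w^2+h^2-1)/2$. By \eqref{tau} and \eqref{ear1},
$$
\tau+3\delta\le\ell(\xi):=\min\bigl\{2,\ \max\{\ell_0(\xi),\,2.78\,\xi-0.78\}\bigr\},
$$
with $\ell_0$ as below. So the left side of \eqref{cost} minus the right side is at least
$$
\Phi=2\sqrt3\,wh+3w-4\min\{w,2-v\}-\ell(\xi)-K,
$$
where
$$
\begin{array}{lll}
\ell_0(\xi)=\xi+0.01,&K=0.546+\frac6\pi(\frac{\sqrt3}2-v)+\frac12(1-w)_+&\text{if $q$ is middle},\\[3pt]
\ell_0(\xi)=\frac98\xi,&K=1&\text{if $q$ is high}.
\end{array}
$$
We show that $\Phi\ge0$ for all $w\ge v$.

For $\frac{\sqrt3}2\le h\le1$ we have $\partial_h\Phi=2\sqrt3\,w-\ell'h\ge0$. Indeed $w\ge\frac12$, and $\ell'\le\frac98$ unless $\xi>0.47$, in which case $w>0.9$. So we may assume $h\le\frac{\sqrt3}2$. Then $h=\sqrt{1-v^2}$ and $\xi=(w^2-v^2)/2$.

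For $w\ge2-v$ we have $\partial_w\Phi=2\sqrt3\,h+3-\ell'w>0$. Indeed $2\sqrt3\,h+3>4.7$, while $\ell'\le2.78$, and $\ell'=0$ unless $w<1.66$.

For $v\le w\le2-v$ we have $\xi\le1$. There $\ell$ is convex and increasing, so $\Phi$ is concave in $w$. It remains to consider $w=v$ and $w=2-v$, where $\Phi$ equals
$$
v(2\sqrt3\,h-1)-\ell(0)-K\qquad\text{and}\qquad(2-v)(2\sqrt3\,h-1)-\ell(2-2v)-K .
$$
Both expressions are concave in $v$, on the middle range and on the high range, because
$$
(vh)''=\frac{v(2v^2-3)}{h^3}<0,\qquad\bigl((2-v)h\bigr)''=\frac{3v-2v^3-2}{h^3}<0 .
$$
Their values at the ends of these ranges are nonnegative:
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{q\text{ middle}}&\multicolumn{2}{c}{q\text{ high}}\\
v&\frac{\sqrt3}2&\frac1{\sqrt2}&\frac1{\sqrt2}&\frac12\\\hline
w=v&0.010&0.018&0.024&0\\
w=2-v&0.006&0.176&0.025&0
\end{array}
$$
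This proves \eqref{cost}.
\end{proof}

Summing Lemma \ref{L:trap} over a wall and using Lemma \ref{L:omega}, we obtain the following.

\begin{proposition}[Irregular walls]\label{P:irr}
If wall $i$ is irregular, then its trapezoids satisfy $\sum c\ge1$, and
$$
\calE_i\ge4+3\delta_i+\tfrac12B_i-2\Pi_i .
$$
\end{proposition}

\section{Proof of the Erd\H{o}s--Oler conjecture}

\begin{theorem}\label{T:main}
For every integer $m\ge1$, an equilateral triangle of side $m$ contains at most $(m+1)(m+2)/2-2$ points with mutual distances greater than $1$. Consequently
$$
L\Bigl(\frac{k(k+1)}2-1\Bigr)=L\Bigl(\frac{k(k+1)}2\Bigr)=k-1\qquad\text{for all }k\ge2 .
$$
\end{theorem}

\begin{proof}
For $m=1,2$, divide the triangle into $m^2$ unit triangles, each of which holds at most one point. Let $m\ge3$. Take $X$ as in Section \ref{S:conf} and the clusters as in Proposition \ref{P:bulk}. By \eqref{energy} we have to show that $\calE>2$.

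The sum of $c$ over any wall is positive, by Propositions \ref{P:reg} and \ref{P:irr}. So \eqref{slack} gives $\calE>0$, that is, $N<(m+1)(m+2)/2$. Hence Proposition \ref{P:rows} applies. We distinguish three cases.

\smallskip
a) \emph{At least two walls are irregular.} In \eqref{slack}, two walls contribute at least $1$ each and the third a positive amount. So $\calE>2$.

\smallskip
b) \emph{All walls are regular.} Apply Proposition \ref{P:rows} to each base, with $\kappa=2$. Each wall is then seen once from each of its ends, so \eqref{offset} gives
$$
\mu\ge6-(B_1+B_2+B_3).
$$
By Propositions \ref{P:bulk} and \ref{P:reg},
$$
\calE_{bulk}+\calE_1+\calE_2+\calE_3>B_1+B_2+B_3 .
$$
Theorem \ref{T:geo} gives $3\calE>6$.

\smallskip
c) \emph{Exactly one wall is irregular}, say the first. Apply Lemma \ref{L:base} to the base $1$, and Proposition \ref{P:rows} with $\kappa=1$ to the bases $2$ and $3$. Wall $1$ is seen once from each end, and each other wall is seen once. By \eqref{offset},
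$$
\mu\ge2\Pi_1+2-\tfrac12(B_1+B_2+B_3).
$$
By Propositions \ref{P:bulk}, \ref{P:reg} and \ref{P:irr},
$$
\calE_{bulk}+\calE_1+\calE_2+\calE_3>4-2\Pi_1+\tfrac12B_1+B_2+B_3 .
$$
Again Theorem \ref{T:geo} gives $3\calE>6$.

\smallskip
This proves the first statement. Suppose $k(k+1)/2-1$ points at mutual distances at least $1$ lay in a triangle of side less than $k-1$. Dilating it to side $m=k-1$ would contradict the first statement. The triangular lattice gives the matching upper bound.
\end{proof}

\section{Concluding remarks}
The proof never compares the packing with a lattice, and it uses no induction on $m$. The number of particles enters only through \eqref{energy} and through the existence of one short row.

Theorem \ref{T:main} shows that the lattice packing with any one disc removed is optimal. We have not classified all optimal packings of $k(k+1)/2-1$ discs. That would require a study of the equality cases above when distances equal to $1$ are allowed.

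\end{document}
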